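\documentclass{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\def\M{\mathcal{M}}
\def\oM{\overline{\mathcal{M}}}
\def\Q{\mathbb{Q}}
\def\E{\mathbf{E}}
\def\dd{\mathrm{d}}
\DeclareMathOperator*{\Res}{Res}

\title{The sharp vanishing range of the kappa classes via Faber's socle intersection numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $d$-th Miller--Morita--Mumford class is rationally non-zero on the mapping class group of a genus $g$ surface with boundary if and only if $g\geq 2d+1$. For $g\leq 2d$ we show that $\kappa_d$ is divisible by $\psi^{2d+1-g}$ in the Chow ring of $\mathcal{M}_{g,1}$, which answers a question of Pixton. The vanishing comes from a family of tautological relations attached to an isochronous oscillator. The non-vanishing comes from an evaluation of one of these relations, divided by $\psi$, with Faber's socle formula.
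\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Gamma_g^1$ be the mapping class group of a surface of genus $g\geq 1$ with one boundary component, and let $e_d\in H^{2d}(\Gamma_g^1)$, $d\geq 1$, be its Miller--Morita--Mumford classes. All cohomology and Chow groups have rational coefficients. We determine the genus in which $e_d$ first becomes non-zero.

This is a question about the tautological ring $R^*(\M_{g,1})$, which is generated by $\psi$ and the Arbarello--Cornalba classes $\kappa_d$. Indeed, the classifying space of $\Gamma_g^1$ is the circle bundle over $\M_{g,1}$ with Euler class $-\psi$, and $\kappa_d$ pulls back to $(-1)^{d+1}e_d$. By the Gysin sequence,
\begin{align}\label{eq:gysin}
e_d=0 \text{ in } H^{2d}(\Gamma_g^1) \quad\Longleftrightarrow\quad \kappa_d\in\psi\cdot H^{2d-2}(\M_{g,1}).
\end{align}
The following was known:
\begin{itemize}
\item $e_d\neq 0$ for $g\geq 3d$, by stable non-vanishing \cite{Miller,Morita87} and homological stability \cite{Harer,Boldsen}.
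\item $e_d=0$ for $g\leq d+1$, by Looijenga's vanishing theorem \cite{Looijenga}.
\item $e_d$ is a polynomial in $e_1,\dots,e_{d-1}$ for $g<3d$, \cite{Morita03,Ionel}.
\item The ring $R^*(\M_{g,1})$ is determined by computer for $g\leq 19$, \cite{Yin}.
\end{itemize}
The divisibility of $\kappa_d$ by $\psi$ also appears in Pixton's counterexample to Faber's Gorenstein conjecture. Based on computations through genus $25$, he asks whether $\kappa_m$ is always divisible by $\psi^i$ on $\M_{2m+1-i,1}$, $1\leq i\leq m$ \cite[Question 4.2(a)]{Pixton}. We close the gap between $d+1$ and $3d$, and answer this question affirmatively.

\begin{thm}\label{thm:main}
Let $g,d\geq 1$.
\begin{enumerate}
\item If $g\leq 2d$, then $\kappa_d$ is divisible by $\psi^{2d+1-g}$ in the tautological Chow ring $R^*(\M_{g,1})$.
\item If $g\geq 2d+1$, then $\kappa_d$ is not divisible by $\psi$, even in $H^*(\M_{g,1})$.
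\end{enumerate}
In particular, $e_d\neq 0$ in $H^{2d}(\Gamma_g^1)$ if and only if $g\geq 2d+1$.
\end{thm}

We derive two consequences. The monomials $\kappa_{d_1}\cdots\kappa_{d_\ell}$ with $\sum(2d_i+1)\leq g$ are linearly independent on $\M_g$, and their degrees reach $(g-1)/2$, well outside the stable range. Also, Pixton's construction of a multiple of $\lambda_g\lambda_{g-2}$ that vanishes on the boundary of $\oM_g$ can be carried out in every odd genus. We do not determine the whole tautological ring: neither the completeness of the Faber--Zagier relations nor parts (b) and (c) of Pixton's question are settled here.

The proof has two geometric inputs. The first is the relation $\theta^{g+1}=0$ on the universal Jacobian. Its use as a source of tautological relations goes back to Morita \cite{Morita89}, see also \cite{RW,Yin}. The summation over connected graphs that we apply to it is in the spirit of \cite{Ionel,PP}, and the principle that relations express a cancellation of poles is familiar from \cite{Janda}. The second input is Faber's formula
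\begin{align}\label{eq:socle}
\int_{\oM_{g,n}}\lambda_g\lambda_{g-1}\prod_{i=1}^n\psi_i^{d_i}=C_g\,\frac{(2g-3+n)!}{\prod_{i=1}^n(2d_i-1)!!},\qquad C_g=\frac{(-1)^{g-1}B_{2g}}{2^{2g-1}(2g)!}\neq 0,
\end{align}
which we use for $d_1\geq 0$, $d_2,\dots,d_n\geq 1$, $\sum d_i=g-2+n$. It was conjectured in \cite{Faber} and proved in \cite{GP,Givental}; a short proof is given by Blot, Shadrin and Singh \cite{BSS}.

The new ingredients are a particular potential, for which the graph sum is linear in the kappa classes to leading order (Proposition~\ref{prop:relations}), and a positive residue formula for the resulting socle integral (Proposition~\ref{prop:intersection}).

\section{New tautological relations}

Let $g\geq 2$. All integrals with an exponential weight are formal stationary phase expansions. That is, if $f=f_0+\zeta^2/2$ in a local coordinate $\zeta$ at a non-degenerate critical point, oriented as the original coordinate, and $\alpha=\sum_j\alpha_j\zeta^j\dd\zeta$, then
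\begin{align}\label{eq:formal}
\frac{1}{\sqrt{2\pi z}}\int e^{-f/z}\alpha=e^{-f_0/z}\sum_{j\geq 0}(2j-1)!!\,\alpha_{2j}z^j .
\end{align}
As usual, one may change variables in such integrals and expand in formal parameters under the integral sign.

Fix $V\in u^3\Q[[u]]$ and $\omega\in 1+u\Q[[u]]$. Let $x(u)=u^2/2t-V(u)$, where $t$ is a variable. Define $S(\eta)=t\eta^2/2+O(\eta^3)$ and $T_\eta(z)=\sum_{j\geq 0}T_{\eta,j}z^j$ by
\begin{align}\label{eq:ST}
\frac{1}{\sqrt{2\pi z}}\int e^{-(x(u)+\eta u)/z}\,\omega(u)\,\dd u=e^{S(\eta)/z}\,T_\eta(z).
\end{align}
For any series $T=\sum_j T_jz^j$ with invertible constant term we put
\begin{align}
\Omega(T)=T_0^{1-2g}\exp\Big(-\sum_{k\geq 1}\kappa_k\,[z^k]\log T\Big),
\end{align}
and we define
\begin{align}\label{eq:Z}
Z=\frac{1}{\sqrt{2\pi\psi}}\int e^{-S(\eta)/\psi}\,\Omega(T_\eta)\,\dd\eta .
\end{align}
This is a power series in the formal variables $\psi,\kappa_1,\kappa_2,\dots$. Let $Z_d$ be its part of degree $d$, where $\deg\psi=1$ and $\deg\kappa_k=k$.

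\begin{prop}\label{prop:polynomial}
The coefficients of $Z_d$ are Laurent polynomials in $t$. The image of $Z_d$ in $R^d(\M_{g,1})[t^{\pm1}]$ is a polynomial in $1/t$ of degree at most $g-d$.
\end{prop}

\begin{proof}
Let $\pi\colon\mathcal{C}^n\to\M_{g,1}$ be the $n$-th fiber power of the universal curve, with points $p_1,\dots,p_n$ and the marked point $p_0$. Let $K_i$ be the cotangent class at $p_i$, so $K_0=\psi$. Put $D_{ii}=K_i$ and $D_{ij}=-[p_i=p_j]$ for $i\neq j$. Then
\begin{align}\label{eq:diagonals}
D_{ij}D_{jk}=D_{ij}D_{ik}\qquad\text{for $i\neq j$ and all $k$.}
\end{align}
Let $\phi_0,\dots,\phi_n$ be formal centered Gaussian variables with $\E(\phi_i\phi_j)=tD_{ij}$. This means that $\E$ is defined on polynomials in the $\phi_i$ by Wick's rule.

The symmetric theta class on the universal Jacobian, trivialized along the zero section, satisfies $\theta^{g+1}=0$ in the Chow ring \cite{DM}. For $a_i\in\mathbb{Z}$, its pull-back $\theta_a$ under $\sum a_i(p_i-p_0)$ is $\frac12\sum_{i,j\geq 1}a_ia_j(D_{ij}-D_{i0}-D_{j0}+D_{00})$, see \cite{Hain,GZ}. Therefore
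\begin{align}
\E\Big(\sum_{i=1}^n a_i(\phi_i-\phi_0)\Big)^{2N}=(2N-1)!!\,(2t\theta_a)^N=0\qquad\text{for }N>g.
\end{align}
Powers of integral linear forms span all homogeneous polynomials, so $\E$ vanishes on every monomial of degree greater than $2g$ in the differences $\phi_i-\phi_0$.

Put $\mathcal{V}(u,z)=V(u)+z\log\omega(u)$ and consider
\begin{align}
W=\sum_{n\geq 0}\frac{(-1)^n}{n!}\,\pi_*\,\E\prod_{i=1}^n\mathcal{V}(\phi_i-\phi_0,K_i).
\end{align}
Give each $\phi_i$ degree $1/2$. Each factor has degree at least $3/2$, so the sum is finite in each codimension. A term with $N$ Wick contractions is a multiple of $t^N$ and has codimension at most $N$. Thus the codimension $d$ part of $W$ involves only the powers $t^N$ with $d\leq N\leq g$, and it remains to show that $W=t^gZ$.

Let $\E_z$ be the expectation for a single centered Gaussian variable $\phi$ of variance $tz$, and let $s$ be a parameter of degree $1/2$. The series
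\begin{align}
L(s,z)=\log\E_z\,e^{\mathcal{V}(\phi-s,z)/z}=\sum_{k\geq -1}L_k(s)z^k
\end{align}
is a sum over connected Feynman graphs. A graph with $N$ edges and $n$ vertices, of which $l$ come from $\log\omega$, carries the factor $z^k$ with $k=N+l-n$.

The same graphs, with an additional root vertex for $\phi_0^j$, compute the left-hand side of~\eqref{eq:cluster} below. By~\eqref{eq:diagonals}, a spanning tree of a connected component restricts its points to the small diagonal, and every other edge becomes the cotangent class $K$ there. Hence, after applying $(-1)^n\pi_*$, the factor $z^k$ is replaced
\begin{itemize}
\item by $\psi^k$ for the component of the root (the root is not counted in $n$);
\item by $-\bar\kappa_k$ for any other component, where $\bar\kappa_k$ is the push-forward of $K^{k+1}$ from $\mathcal{C}^1$. We have $\bar\kappa_{-1}=0$, $\bar\kappa_0=2g-2$, and $\bar\kappa_k=\kappa_k-\psi^k$ for $k\geq 1$.
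\end{itemize}
This gives
\begin{align}\label{eq:cluster}
\sum_{n\geq 0}\frac{(-1)^n}{n!}\pi_*\E\Big(\phi_0^j\prod_{i=1}^n\mathcal{V}(\phi_i-s,K_i)\Big)
=\frac{\E_\psi\big(\phi^je^{\mathcal{V}(\phi-s,\psi)/\psi}\big)}{e^{L(s,\psi)}}\exp\Big(-\sum_{k\geq 0}\bar\kappa_kL_k(s)\Big).
\end{align}
The right-hand side is computed in formal variables. It has no negative powers of $\psi$, since the fraction is the sum over connected rooted graphs.

Now take the coefficient of $s^j$ and sum over $j$. This substitutes $s=\phi_0$ under $\E$ on the left and $s=\phi$ under $\E_\psi$ on the right. As $\mathcal{V}(0,\psi)=0$, we obtain
\begin{align}\label{eq:W}
W=\E_\psi\exp\Big(-\frac{L_{-1}(\phi)}{\psi}-(2g-1)L_0(\phi)-\sum_{k\geq 1}\kappa_kL_k(\phi)\Big).
\end{align}
Finally, the substitution $\phi=u+t\eta$ in the definition of $L$ shows that
\begin{align}
e^{L(t\eta,z)}=t^{-1/2}\,e^{(S(\eta)-t\eta^2/2)/z}\,T_\eta(z).
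\end{align}
So the change of variable $\phi=t\eta$ turns the right-hand side of~\eqref{eq:W} into $t^gZ$.
\end{proof}

From now on we specialize to
\begin{align}\label{eq:potential}
x(u)=\frac{u^2}{2}\Big(\frac{1}{1+u}+c\Big),\qquad \omega(u)=(1+u)^{-3/2}.
\end{align}
Here $1/t=1+c$, and $V$ does not depend on $c$. In the coordinate $q=(1+u)^{-1/2}$ we have $\omega\,\dd u=-2\,\dd q$, and for $c=0$ the potential is $(q-1/q)^2/2$. This is the classical isochronous oscillator, see e.g.~\cite{CV}. We expand $Z$ at $c=0$ and put
\begin{align}
\mathsf{R}_{N,d}=[c^N]\,Z_d\in\Q[\psi,\kappa_1,\kappa_2,\dots].
\end{align}

\begin{prop}\label{prop:relations}
We have $\mathsf{R}_{N,d}=0$ in $R^d(\M_{g,1})$ whenever $N+d>g$. Moreover,
\begin{align}\label{eq:shape}
Z=G(c,\psi)+\sum_{1\leq n<M}c^M\,P_{M,n}\,G_{M,n}(c,\psi),
\end{align}
where
\begin{itemize}
\item $P_{M,n}$ is a polynomial of degree $n$ in the kappa classes, and $P_{n+1,n}$ is a non-zero multiple of $\kappa_n$;
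\item $G$ and $G_{M,n}$ belong to $\Q[[c,\psi]]$, and
\begin{align}\label{eq:G}
G_{M,n}(0,\psi)=\sum_{j\geq 0}\frac{(3M+n+2j-2)!}{(3M+n-2)!}\,\frac{\psi^j}{2^jj!}.
\end{align}
\end{itemize}
\end{prop}

\begin{proof}
The vanishing follows from Proposition~\ref{prop:polynomial}, since $1/t=1+c$.

Put $U=1+u$, and for a function $h$ of $U$ write
\begin{align}
\langle h\rangle=\frac{1}{\sqrt{2\pi z}}\int h\,e^{-(U+U^{-1}-2)/2z}\,U^{-3/2}\dd U .
\end{align}
This is a formal version of the inverse Gaussian distribution. The coordinate in~\eqref{eq:formal} is $\zeta=U^{1/2}-U^{-1/2}$, and $U^{-3/2}\dd U=\dd\zeta-\dd\sqrt{4+\zeta^2}$. The second summand does not contribute to~\eqref{eq:formal}, so $\langle1\rangle=1$. Define
\begin{align}
F(\gamma,z)=\log\big\langle e^{-\gamma U^2/2z}\big\rangle=\sum_{k\geq -1}f_k(\gamma)z^k .
\end{align}
With $r=\sqrt{1-2c+2\eta}$ we have $2(x+\eta u)=U^{-1}+r^2U+cU^2-(1+r^2+c)$. The substitution $U\mapsto U/r$ in~\eqref{eq:ST} gives
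\begin{align}\label{eq:scaling}
\frac{S(\eta)}{z}+\log T_\eta(z)=\frac{(r-1)^2+c}{2z}+F\Big(\frac{c}{r^3},\frac zr\Big).
\end{align}
For $c=0$ this reads $\log\langle e^{-\eta u/z}\rangle=(1+\eta-\sqrt{1+2\eta})/z$. Hence the $m$-th cumulant of $U$ is the monomial $(2m-3)!!\,z^{m-1}$ for all $m\geq 1$.

The coefficient of $\gamma^N$ in $F$ is $(-2z)^{-N}/N!$ times the $N$-th cumulant of $U^2$. By the Leonov--Shiryaev formula \cite{LS}, this cumulant is a sum over the set partitions $\sigma$ of $\{1,\dots,2N\}$ whose join with $\{\{1,2\},\dots,\{2N-1,2N\}\}$ has one block. The summand is the product of the cumulants of $U$ whose orders are the sizes of the blocks of $\sigma$. So a partition with $|\sigma|$ blocks contributes to $F$ a multiple of $\gamma^Nz^{N-|\sigma|}$. The highest power of $z$ comes only from $|\sigma|=1$, and we conclude that
\begin{align}\label{eq:key}
f_k(\gamma)=\frac{(4k+1)!!}{(k+1)!}\Big(-\frac\gamma2\Big)^{k+1}+O(\gamma^{k+2}),\qquad k\geq 1.
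\end{align}

Thus a monomial of degree $n$ with $\ell$ kappa factors occurs in $\exp(-\sum_{k\geq 1}\kappa_kf_k(\gamma))$ with a coefficient of order exactly $n+\ell$ in $\gamma$. We can therefore write
\begin{align}
\exp\Big(-\sum_{k\geq 1}\kappa_kf_k(\gamma)\Big)=1+\sum_{1\leq n<M}P_{M,n}\gamma^M,
\end{align}
and $P_{n+1,n}$ is a non-zero multiple of $\kappa_n$. By~\eqref{eq:scaling},
\begin{align}
\Omega(T_\eta)=T_{\eta,0}^{1-2g}\Big(1+\sum_{1\leq n<M}c^MP_{M,n}\,r^{-3M-n}\Big).
\end{align}
We substitute this in~\eqref{eq:Z}. The critical value of $S$ is zero for every $c$, so each term gives a power series in $c$ and $\psi$, which proves~\eqref{eq:shape}. For $c=0$ we have $T_{\eta,0}=1$, $S=(r-1)^2/2$ and $\dd\eta=r\,\dd r$. So $G_{M,n}(0,\psi)$ is the formal mean of $r^{1-3M-n}$ for a Gaussian variable $r$ with mean $1$ and variance $\psi$, and this is~\eqref{eq:G}.
\end{proof}

For example, $\mathsf{R}_{2,1}=\frac{15}{8}(\psi-\kappa_1)$ for $g=2$, and $\mathsf{R}_{2,2}=\frac{315}{8}\psi(5\psi-\kappa_1)$ for $g=3$.

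\section{Intersection numbers with the socle class}

In this section $g=2d+1$, $d\geq 1$. By~\eqref{eq:shape}, the coefficient of $c^{d+1}$ in $Z$ has degree at most $d$ in the kappa classes. Hence there is a polynomial $Q_d$ of degree $d$ such that
\begin{align}\label{eq:Q}
\mathsf{R}_{d+1,d+1}=\psi\,Q_d\quad\text{in }\Q[\psi,\kappa_1,\kappa_2,\dots].
\end{align}
Since $2d+2>g$, Proposition~\ref{prop:relations} shows that $\psi Q_d=0$ on $\M_{g,1}$.

\begin{prop}\label{prop:intersection}
For $g=2d+1$ we have $\int_{\oM_{g,1}}\lambda_g\lambda_{g-1}\,\kappa_d\,Q_d\neq 0$.
\end{prop}

\begin{proof}
We first rewrite Faber's formula as a residue. For $T=\sum_jT_jz^j$ let $\widehat T(\zeta)=\sum_jT_j\zeta^{2j+1}/(2j+1)!!$. Define a linear functional $\Lambda$ on $\psi^{-1}\Q[\psi,\kappa_1,\kappa_2,\dots]$ by
\begin{align}\label{eq:Lambda}
\Lambda\big(\psi^a\,\Omega(T)\big)=\Res_{\zeta=0}\frac{\zeta^{2a}\,\dd\zeta}{(2a-1)!!\;\widehat T(\zeta)^{2g-1}},\qquad a\geq -1,
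\end{align}
where $(-1)!!=1$ and $(-3)!!=-1$. Both sides are homogeneous of degree $1-2g$ in $T$, and the coefficients of $\log T$ are independent variables. So this determines $\Lambda$ on all monomials, and $\Lambda$ vanishes outside degree $g-1$.

For $T_0=1$ and $a\geq 0$, the class $\psi^a\Omega(T)$ is the sum over $m\geq 0$ of the push-forwards of $\frac1{m!}\psi_1^a\prod_{i=2}^{m+1}\psi_i(1-T(\psi_i))$ from $\oM_{g,1+m}$, see \cite{AC,KMZ}. We apply~\eqref{eq:socle} and the identity $\sum_m\frac{(2g-2+m)!}{m!}Y^m=(2g-2)!\,(1-Y)^{1-2g}$, and find that
\begin{align}
\int_{\oM_{g,1}}\lambda_g\lambda_{g-1}\,\alpha=C_g\,(2g-2)!\;\Lambda(\alpha)\qquad\text{for }\alpha\in\Q[\psi,\kappa_1,\kappa_2,\dots].
\end{align}
For degree reasons $\Lambda(\kappa_dQ_d)=[c^{d+1}]\,\Lambda(\psi^{-1}\kappa_dZ)$. We show that this number is positive.

Let $\partial=\zeta^{-1}\partial_\zeta$ and $\Phi=\widehat{z^dT}\big/\widehat T^{2g}$. Replace $T$ by $(1+\epsilon z^d)T$ in~\eqref{eq:Lambda}, differentiate at $\epsilon=0$, and integrate by parts. For $a\geq 0$ this gives
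\begin{align}\label{eq:insertion}
\Lambda\big(\psi^{a-1}\kappa_d\,\Omega(T)\big)=(2g-1)\Res_{\zeta=0}\frac{\zeta^{2a-2}\,\Phi\,\dd\zeta}{(2a-3)!!}=-(2g-1)\Res_{\zeta=0}\frac{\zeta^{2a}\,\partial\Phi\,\dd\zeta}{(2a-1)!!}.
\end{align}
Let $\xi=\sqrt t\,\eta+O(\eta^2)$ be defined by $S(\eta)=\xi^2/2$. By~\eqref{eq:formal},
\begin{align}
Z=\sum_{a\geq 0}(2a-1)!!\,\psi^a\,[\xi^{2a}]\Big(\Omega(T_\eta)\frac{\dd\eta}{\dd\xi}\Big).
\end{align}
We apply~\eqref{eq:insertion} with $T=T_\eta$. The double factorials cancel. Since $\partial\Phi$ is odd in $\zeta$, the odd powers of $\xi$ may be included in the sum without changing the residue. Thus
\begin{align}\label{eq:diagonal}
\Lambda(\psi^{-1}\kappa_dZ)=-(2g-1)\Res_{\xi=0}\,(\partial\Phi)\big|_{\zeta=\xi}\,\dd\eta .
\end{align}

Next we express the right-hand side through $x$ and $\omega$. Let $X=\zeta^2/2-S(\eta)$, so that $\partial=\partial_X$ for fixed $\eta$. Let $u_\pm$ be the two solutions of $x(u)+\eta u=X$, at which the coordinate of~\eqref{eq:formal} takes the values $\pm\zeta$. Then for $k\geq 0$
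\begin{align}
2\,\widehat{z^kT_\eta}(\zeta)=\frac1{k!}\int_{u_-}^{u_+}\big(X-x(v)-\eta v\big)^k\omega(v)\,\dd v .
\end{align}
For $k=0$ this follows from~\eqref{eq:formal}. For $k>0$ both sides vanish at $\zeta=0$, and $\partial$ lowers $k$ by one on both sides.

At $\zeta=\xi$ we have $X=0$ and $u_+=0$. We use $u=u_-$ as the local coordinate in~\eqref{eq:diagonal}. Then $\eta=-x(u)/u$ and $\dd\eta=-(x'(u)+\eta)\,\dd u/u$. Put
\begin{align}
y=\int_0^u\omega(v)\,\dd v,\qquad J_k=\frac1{k!}\int_0^u\big(-x(v)-\eta v\big)^k\omega(v)\,\dd v .
\end{align}
At $\zeta=\xi$ we get $2\widehat{T_\eta}=-y$, $2\widehat{z^kT_\eta}=-J_k$, and
\begin{align}
2\,\partial\widehat{T_\eta}\;\dd\eta=\Big(\frac1\eta-\frac{\omega(u)}{x'(u)+\eta}\Big)\dd\eta=\frac{\dd\eta}{\eta}+\frac{\omega(u)\,\dd u}{u}.
\end{align}
Therefore
\begin{align}\label{eq:residue}
\Lambda(\psi^{-1}\kappa_dZ)=(2g-1)\,2^{2g-1}\Res_{u=0}\bigg(\frac{J_{d-1}\,\dd\eta}{y^{2g}}+\frac{2g\,J_d}{y^{2g+1}}\Big(\frac{\dd\eta}{\eta}+\frac{\omega(u)\,\dd u}{u}\Big)\bigg).
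\end{align}

It remains to extract the coefficient of $c^{d+1}$. For the potential~\eqref{eq:potential}, $y$ is independent of $c$, $\eta$ is linear in $c$, and
\begin{align}
-x(v)-\eta v=\frac{v(u-v)}{2}\Big(\frac{1}{U(1+v)}+c\Big),\qquad
\frac{\dd\eta}{\eta}=\frac{\dd u}{u}-\frac{\dd u}{U}+\frac{c\,\dd u}{1+cU}.
\end{align}
So $J_k$ is a polynomial of degree $k$ in $c$. All terms of~\eqref{eq:residue} are polynomials of degree at most $d$ in $c$, except for the one that contains $c\,\dd u/(1+cU)$. For a polynomial $p$ of degree at most $d$ we have $[c^d]\,p(c)/(1+cU)=(-U)^dp(-1/U)$. Hence
\begin{align}
\Lambda(\kappa_dQ_d)=\frac{2g(2g-1)\,2^{2g-1-d}}{d!}\Res_{u=0}\frac{\dd u}{y^{2g+1}}\int_0^u\Big(\frac{v^2}{1+v}\Big)^d(u-v)^d\,\omega(v)\,\dd v .
\end{align}
Finally, put $y=2w$, so that $u=u(w)=(1-w)^{-2}-1$, and substitute $v=u(\tau w)$. With
\begin{align}
h(w)=\frac{u(w)^2}{1+u(w)}=(2w+w^2+w^3+\cdots)^2
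\end{align}
we obtain
\begin{align}\label{eq:positive}
\Lambda(\kappa_dQ_d)=\frac{g(2g-1)}{2^d\,d!}\,[w^{4d+1}]\;u'(w)\int_0^1h(\tau w)^d\big(u(w)-u(\tau w)\big)^d\,\dd\tau .
\end{align}
For $0<\tau<1$ the integrand is a series in $w$ with non-negative coefficients, and its coefficient of $w^{3d}$ is positive. All coefficients of $u'(w)=2(1-w)^{-3}$ are positive. Since $4d+1\geq 3d$, the number~\eqref{eq:positive} is positive.
\end{proof}

For $d=1$, Equation~\eqref{eq:positive} gives $\Lambda(\kappa_1Q_1)=210$. This agrees with the direct computation from $Q_1=\frac{315}{8}(5\psi-\kappa_1)$, $\Lambda(\kappa_1\psi)=5/3$ and $\Lambda(\kappa_1^2)=3$.

\section{The vanishing range of the kappa classes}

We now combine Propositions~\ref{prop:relations} and~\ref{prop:intersection}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start with part (1). For $g\leq d$ we have $R^d(\M_{g,1})=0$, by \cite{Looijenga} for $g\geq 2$ and trivially for $g=1$. So let $d+1\leq g\leq 2d$, and put $b=g-1-d\geq 0$. Let $I\subset R^*(\M_{g,1})$ be the ideal generated by $\psi^{d-b}=\psi^{2d+1-g}$. We prove by induction on $N$ that
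\begin{align}\label{eq:induction}
\psi^{d-n}P_{N,n}\in I\qquad\text{for }1\leq n<N\leq d+1.
\end{align}
The case $(N,n)=(d+1,d)$ is the required statement.

For $n\leq b$ there is nothing to prove. So fix $N$ with $m=N-1-b>0$, and consider the $m$ remaining classes, those with $n=b+1+j$, $0\leq j<m$. We also have $m$ relations $\psi^{d-d'}\mathsf{R}_{N,d'}=0$, one for each $d'$ with $g-N<d'\leq d$. Write $d'=b+1+i$, so that $i\geq d+1-N\geq 0$.

In these relations, the terms of~\eqref{eq:shape} with $M<N$ lie in $I$ by induction, and so does the term coming from $G$, which is a multiple of $\psi^d$. By~\eqref{eq:G}, with $A=3N+b-1$, we are left with
\begin{align}\label{eq:system}
\sum_{j=0}^{m-1}\frac{(A+2i-j)!}{(i-j)!}\cdot\frac{2^j\,\psi^{d-b-1-j}P_{N,b+1+j}}{(A+j)!}\in I ,
\end{align}
where $1/(i-j)!=0$ for $j>i$. After division of the row $i$ by $(A+2i-m+1)!/i!$, the matrix of this system has the entries $p_j(i)$, where
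\begin{align}
p_j(Y)=\prod_{l=0}^{j-1}(Y-l)\prod_{l=j}^{m-2}(A+2Y-l),\qquad 0\leq j<m.
\end{align}
The polynomial $p_j$ has degree $m-1$ and vanishes at $0,\dots,j-1$. It does not vanish at $j$, since $A>m$. Thus $p_0,\dots,p_{m-1}$ form a basis of the polynomials of degree less than $m$, and the matrix of their values at any $m$ distinct points is invertible. So~\eqref{eq:system} implies~\eqref{eq:induction}.

For part (2), let first $g=2d+1$. The kernel of $H^*(\oM_{g,1})\to H^*(\M_{g,1})$ is spanned by push-forwards from the normalizations of the boundary divisors \cite[Corollaire 8.2.8]{Deligne}, and $\lambda_g\lambda_{g-1}$ vanishes on each of them \cite{Faber}. So Proposition~\ref{prop:intersection} shows that $\kappa_dQ_d\neq 0$ in $H^*(\M_{g,1})$. Since $\psi Q_d=0$, the class $\kappa_d$ is not a multiple of $\psi$, and $e_d\neq 0$ on $\Gamma^1_{2d+1}$ by~\eqref{eq:gysin}. For $g>2d+1$ the class $e_d$ restricts to $e_d$ on the subgroup $\Gamma_{2d+1}^1\subset\Gamma_g^1$, so it is non-zero, and we apply~\eqref{eq:gysin} again.
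\end{proof}

\begin{cor}\label{cor:independence}
The monomials $e_{d_1}\cdots e_{d_\ell}$ with $\sum_{i=1}^\ell(2d_i+1)\leq g$ are linearly independent in $H^*(\Gamma_g^1)$. Hence, for $g\geq 2$, so are the corresponding monomials $\kappa_{d_1}\cdots\kappa_{d_\ell}$ in $H^*(\M_g)$ and in $R^*(\M_g)$.
\end{cor}

\begin{proof}
We use the product argument of \cite{Miller,Morita87}. By Theorem~\ref{thm:main} there are classes $a_d\in H_{2d}(\Gamma^1_{2d+1})$ with $\langle e_d,a_d\rangle=1$. For a partition $\mu=(d_1,\dots,d_\ell)$ as in the statement, disjoint subsurfaces give a homomorphism $\prod_i\Gamma^1_{2d_i+1}\to\Gamma^1_g$. Let $a_\mu$ be the image of $a_{d_1}\times\cdots\times a_{d_\ell}$. Each $e_d$ pulls back to the sum of the classes $e_d$ of the factors. So $\langle e_\nu,a_\mu\rangle=0$ unless $\nu$ refines $\mu$, and $\langle e_\mu,a_\mu\rangle=|\mathrm{Aut}(\mu)|$. The pairing matrix is triangular with non-zero diagonal.
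\end{proof}

Every monomial of degree at most $g/3$ satisfies the condition of Corollary~\ref{cor:independence}. In particular, this recovers the absence of relations in these degrees without any use of homological stability.

The next statement is the application for which part (1) of Theorem~\ref{thm:main} was asked in \cite{Pixton}, and the reduction is taken from there.

\begin{cor}
Let $g=2m+1\geq 3$, and let $j_h\colon\oM_{h,1}\times\oM_{g-h,1}\to\oM_g$ be the gluing maps. There are polynomials $A_h$ of degree $m-1$ in the $\psi$- and $\kappa$-classes of the two factors such that
\begin{align}\label{eq:detector}
\lambda_g\lambda_{g-2}\Big(\kappa_m+\sum_{h=1}^m(j_h)_*A_h\Big)
\end{align}
pulls back to zero under all gluing maps. Thus it defines a linear functional on $R^m(\M_{2m+1})$.
\end{cor}

\begin{proof}
The class $\lambda_g$ vanishes on the divisor of irreducible nodal curves. The pull-back $j_h^*(\lambda_g\lambda_{g-2})$ is the product of the classes $\lambda_h\lambda_{h-1}$ and $\lambda_{g-h}\lambda_{g-h-1}$, which vanishes on the boundary of $\oM_{h,1}\times\oM_{g-h,1}$. So it suffices to make the bracket in~\eqref{eq:detector} vanish on $\M_{h,1}\times\M_{g-h,1}$. There it equals $\kappa_m'+\kappa_m''-(\psi'+\psi'')A_h$, where the primes refer to the two factors.

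Since $h\leq m$, we have $\kappa_m'=0$ and $(\psi')^h=0$. By Theorem~\ref{thm:main}, $\kappa_m''=(\psi'')^h\beta$ for a tautological class $\beta$. We take
\begin{align*}
A_h=\beta\cdot\frac{(\psi'')^h-(-\psi')^h}{\psi'+\psi''}. &\qedhere
\end{align*}
\end{proof}

\end{document}
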